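\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\title[Spectra of cut and project potentials]{Zero measure spectrum and eigenvalues for cut and project potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study discrete Schr\"odinger operators on the line whose potentials come from cut and project sets. For internal spaces of every dimension, all totally irrational slopes, and all polytopal or semialgebraic windows, we prove that the spectrum is a Cantor set of Lebesgue measure zero. The same holds for every aperiodic minimal subshift of linear complexity. On the other hand, for every irrational slope which is not badly approximable, we construct an interval window for which the operator has an eigenvalue. These results settle a conjecture of Damanik on pattern Sturmian potentials: its first assertion is true and its second is false.
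\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

The standard model for an electron in a one dimensional quasicrystal is a Schr\"odinger operator whose potential is read from a cut and project set. In the Sturmian case the internal space is a line and the window is an interval of one special length. Two facts are then known for all parameters. The spectrum is a Cantor set of measure zero, by work of S\"ut\H{o} \cite{Suto} and Bellissard, Iochum, Scoppola and Testard \cite{BIST}, and there are no eigenvalues, by work of Damanik, Killip and Lenz \cite{DKL}. This paper is about what remains of these facts for other windows and in higher codimension.

The main route to zero measure is due to Lenz \cite{Lenz} and Damanik and Lenz \cite{DL1}. It requires Boshernitzan's condition, that for infinitely many $n$ every word of length $n$ has frequency at least $c/n$. For an interval window this condition holds for almost every length, but it fails for some lengths whenever the slope is not badly approximable \cite{DL2}. It also fails whenever the number of words grows faster than linearly, which is the usual situation for polytopal windows in higher codimension. In codimension two, Chaika, Damanik, Fillman and Gohlke \cite{CDFG} obtained zero measure for almost every slope by using special fractal windows adapted to the slope. Avila, Damanik and Zhang \cite{ADZ} showed that the spectrum of an aperiodic minimal subshift can have positive measure. For Diophantine slopes and rectangular windows they proved the weaker statement that the density of states measure is singular.

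As for eigenvalues, with an arbitrary interval as the window they are absent for almost every slope and almost every phase \cite{DP}, and for every slope and a generic phase \cite{HKS}. Damanik \cite[Conjecture 2.1.1]{Problems} conjectured that both of the Sturmian facts hold for all \emph{pattern Sturmian} potentials. This class includes the codings of irrational rotations by arbitrary intervals. It also includes certain Toeplitz sequences, which were treated in \cite{DLQ} (see also \cite{LQ}).

Our starting point is the approach of Haynes, Koivusalo, Sadun and Walton \cite{HKSW} to frequencies of patches. They identify patches with the regions cut out of the window by translates of its boundary, and frequencies with volumes, and they control these regions by Diophantine approximation. We use this correspondence in a different way. Since there are only polynomially many regions, for almost every energy the transfer matrices of neighboring patches never come close to cancelling. Since a typical region contains a reasonably large ball, Dirichlet's Theorem makes a typical patch recur quickly. \emph{One such patch with a large transfer matrix is then enough to remove the energy from the spectrum.} No lower bound for the frequencies of the other patches is needed, and therefore no Diophantine hypothesis.

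\subsection{Definitions and results}

For a bounded function $V:\Z\to\R$, let $H_V$ act on $\ell^2(\Z)$ by
\[(H_V\psi)(n)=\psi(n+1)+\psi(n-1)+V(n)\psi(n).\]
A {\bf subshift} is a nonempty closed shift invariant set $X$ of sequences with values in a finite subset of $\R$. Its {\bf language} $\cL$ is the set of finite words occurring in its elements, and its {\bf complexity} $p(n)$ is the number of words of length $n$ in $\cL$. If $X$ is minimal, then the operators $H_V$, $V\in X$, have a common spectrum $\Sigma$.

The {\bf transfer matrix} of a word $w=w_1\cdots w_n$ at the energy $E\in\R$ is
\[A_E(w)=\begin{pmatrix}E-w_n&-1\\1&0\end{pmatrix}\cdots\begin{pmatrix}E-w_1&-1\\1&0\end{pmatrix},\]
and $N_E(w)$ denotes its Hilbert--Schmidt norm. Given an ergodic measure on $X$, Kingman's Theorem shows that for each $E$ the quantity $n^{-1}\log N_E(V(1)\cdots V(n))$ converges almost surely to a constant $L(E)\ge0$, the {\bf Lyapunov exponent}.

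Let $\alpha\in\R^d$ be {\bf totally irrational}, so that $1,\alpha_1,\dots,\alpha_d$ are linearly independent over $\Q$. We call $f:\T^d\to\R$ {\bf tame} if it takes finitely many values and its level sets, viewed in $[0,1)^d$, are semialgebraic. Finite unions of polytopes and balls are examples of such sets. Put
\[V_\omega(n)=f(\omega+n\alpha),\qquad\omega\in\T^d.\]
If $f$ is a multiple of the indicator function of a window, then the support of $V_\omega$ is a cut and project set with $d$ dimensional internal space. We call $\omega$ {\bf regular} if $\omega+\Z\alpha$ avoids the set $\partial f$ of discontinuities of $f$. Almost every point is regular. Let $X_{\alpha,f}$ be the closure of the set of $V_\omega$ with $\omega$ regular. A word which starts at a regular point also starts at all nearby points, so $X_{\alpha,f}$ is minimal. We equip it with the image of Haar measure.

\begin{theorem}\label{THM.CutProj}
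Let $d\ge1$, let $\alpha\in\R^d$ be totally irrational, and let $f$ be tame and not almost everywhere constant. Then the spectrum $\Sigma$ of $X_{\alpha,f}$ is a Cantor set of Lebesgue measure zero. Moreover, the set $\{E\in\Sigma:L(E)>0\}$ has Hausdorff dimension zero.
\end{theorem}

To our knowledge this is new even for $d=1$. It implies that every continuous function on $\T^d$ is a uniform limit of step functions which give zero measure spectrum. That statement was proved in \cite{CDFG} for $d=2$ and almost every $\alpha$, and we obtain it for every $d$ and every totally irrational $\alpha$.

When the complexity is linear we can dispense with the torus.

\begin{theorem}\label{THM.Linear}
If $X$ is an infinite minimal subshift with $\liminf_{n\to\infty}p(n)/n<\infty$, then $\Sigma$ is a Cantor set of Lebesgue measure zero.
\end{theorem}

Boshernitzan's condition implies the hypothesis on $p(n)$, so this contains the zero measure theorem of \cite{DL1}. It does not assume unique ergodicity. It applies to all Arnoux--Rauzy subshifts and to all aperiodic codings of minimal interval exchanges by finitely many intervals, where \cite{DL2} covers almost all parameters.

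The second Sturmian fact does not survive a change of window.

\begin{theorem}\label{THM.Eigen}
Let $\alpha\in\R$ be irrational and not badly approximable, and let $\lambda\in\R\setminus\{0\}$. There is a number $b\in(0,1/2)$, not in $\Z+\alpha\Z$, such that the operator with potential
\[V(n)=\begin{cases}\lambda&\text{if }\|n\alpha\|\le b,\\0&\text{otherwise}\end{cases}\]
has an eigenvalue.
\end{theorem}

The condition on $b$ says that the phase $0$ is regular, so $V$ belongs to the minimal subshift. We do not know whether eigenvalues can occur for badly approximable $\alpha$.

For $x\in\{0,1\}^\Z$, let $p^*(n)$ be the maximum, over sets $F\subset\Z$ of size $n$, of the number of patterns $(x_{i+j})_{j\in F}$ with $i\in\Z$. Kamae and Zamboni \cite{KZ} proved that $p^*(n)\ge2n$ for sequences which are not eventually periodic, and $x$ is {\bf pattern Sturmian} if equality holds for all $n$. Such a sequence has $p(n)\le2n$. The sequence $V/\lambda$ in Theorem \ref{THM.Eigen} is pattern Sturmian, because $n$ translates of an arc divide the circle into at most $2n$ pieces. This gives the following answer to Damanik's conjecture.

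\begin{corollary}
Let $\lambda\in\R\setminus\{0\}$. For every uniformly recurrent pattern Sturmian sequence $x$, the spectrum of $H_{\lambda x}$ is a Cantor set of measure zero. There are such sequences for which the spectrum is not purely singular continuous.
\end{corollary}

The conjecture is posed for recurrent sequences. By the classification of Le, Pavlov and Schlortt \cite{LPS}, recurrent pattern Sturmian sequences are rotation codings or belong to Toeplitz subshifts, and so they are uniformly recurrent.

\subsection{Summary of notation}
For $x\in\R^d$ or $\T^d$, $\|x\|$ is the distance to $\Z^d$ in the maximum norm, and $B(x,r)$ is the corresponding open ball in $\T^d$. Euclidean, $\ell^2$ and operator norms are written $\|\cdot\|_2$. We use $|\cdot|$ for Lebesgue measure and for the length of a word. The words ${}^-w$ and $w^-$ are obtained from $w$ by deleting its first and its last letter, respectively. We drop the subscript from $A_E$ and $N_E$ when the energy is fixed. Note that $N\ge1$, that $N(uv)\le N(u)N(v)$, and that $A(w)^{-1}$ also has Hilbert--Schmidt norm $N(w)$.

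\section{Results from spectral theory and Diophantine approximation}

The first part of the next theorem is standard. The second part is a form of Johnson's Theorem \cite{Johnson}. Proofs of both can be found in \cite{DF}.

\begin{theorem}\label{THM.Johnson}
If $X$ is a minimal subshift, then $\Sigma$ has no isolated points. For each $E\in\Sigma$ there is a $V\in X$ for which $H_V\psi=E\psi$ has a nonzero bounded solution.
\end{theorem}

In particular, $\Sigma$ is a Cantor set as soon as it has measure zero. Our only source of growth for transfer matrices is the following result.

\begin{theorem}[Kotani \cite{Kotani}]\label{THM.Kotani}
If an ergodic measure on a subshift is not supported on a periodic orbit, then $L(E)>0$ for almost every $E\in\R$.
\end{theorem}

We also need two classical facts about resolvents, for which see \cite{AW,DF}.

\begin{lemma}[Boole]\label{LEM.Boole}
If $H$ is a real symmetric matrix, $\phi$ is a unit vector and $t>0$, then
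\[\big|\{E\in\R:|\langle\phi,(E-H)^{-1}\phi\rangle|>t\}\big|=2/t.\]
\end{lemma}

\begin{lemma}[Combes--Thomas]\label{LEM.CT}
If $E$ is at distance at least $\gamma>0$ from the spectrum of $H_V$, then $G=(H_V-E)^{-1}$ satisfies $|G(i,j)|\le Ce^{-c|i-j|}$, with $C,c>0$ depending only on $\gamma$.
\end{lemma}

In the situation of Lemma \ref{LEM.CT} there are solutions $\phi_\pm$ of $H_V\phi=E\phi$ such that
\begin{equation}\label{EQN.Weyl}
G(i,j)=G(j,i)=\phi_-(i)\phi_+(j)\qquad\text{for }i\le j.
\end{equation}

From Diophantine approximation we use Dirichlet's Theorem: for $x\in\T^d$ and an integer $Q\ge1$, there is an integer $1\le q\le Q^d$ with $\|qx\|<1/Q$. Finally, if $q<q'$ are consecutive denominators of convergents to an irrational number $\alpha$, then
\begin{equation}\label{EQN.Best}
0<\|j\alpha\|<\|q\alpha\|\quad\text{implies}\quad|j|\ge q'.
\end{equation}
The ratio $q'/q$ is unbounded exactly when $\alpha$ is not badly approximable.

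\section{Regions of the torus and resonant energies}

We begin with the two properties of tame functions which we will use. Write
\[w(\omega,n)=f(\omega)f(\omega+\alpha)\cdots f(\omega+(n-1)\alpha).\]
The language of $X_{\alpha,f}$ consists of these words with $\omega$ regular. As in \cite[Section 3]{HKSW}, the word $w(\omega,n)$ is constant on each region cut out by the translates $\partial f-i\alpha$, $0\le i<n$.

\begin{lemma}\label{LEM.Regions}
Let $f$ be tame.
\begin{enumerate}
\item[(i)] The complexity of $X_{\alpha,f}$ is $O(n^d)$.
\item[(ii)] For all sufficiently large $\ell$, every set $S\subset\T^d$ of measure at least $1/2$ contains a point $\omega_0$ such that $w(\cdot,\ell)$ is constant on $B(\omega_0,\ell^{-2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\omega\in[0,1)^d$, the representative of $\omega+i\alpha$ in $[0,1)^d$ is one of $2^d$ fixed translates of $\omega$, and the signs of $d$ affine functions decide which one. Hence $w(\omega,n)$ is determined by the signs of $O(n)$ polynomials in $\omega$ of bounded degree. Such a family takes $O(n^d)$ sign vectors \cite{PR}, which proves (i).

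The set $\partial f$ lies in the zero set of a nonzero polynomial on the closed cube, so its $r$-neighborhood has measure $O(r)$ \cite{Wongkew}. The points within $\ell^{-2}$ of one of the sets $\partial f-i\alpha$, $0\le i<\ell$, therefore have measure $O(1/\ell)$. Any other point of $S$ satisfies (ii).
\end{proof}

The rest of this section applies to general subshifts. For words $u,v$ and $\delta>0$, define
\[\cR(u,v,\delta)=\{E\in\R:N_E(uv)<\delta N_E(u)N_E(v)\}.\]
The important feature of the next estimate is that it does not depend on the words.

\begin{lemma}\label{LEM.Cancel}
If $|u|,|v|\ge2$ and $\delta\le1/8$, then $\cR(u,v,\delta)$ is a union of at most $|uv|+1$ intervals, and its measure is at most $256\delta$.
\end{lemma}

\begin{proof}
After squaring, the set is defined by a polynomial inequality of degree at most $2|uv|$. This bounds the number of intervals.

Let $H_w$ be the tridiagonal matrix with diagonal $w$ and off-diagonal entries $1$. Put $P(w)=\det(E-H_w)$, with the value $1$ for the empty word. For $|w|\ge2$ we have
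\[A(w)=\begin{pmatrix}P(w)&-P({}^-w)\\P(w^-)&-P({}^-w^-)\end{pmatrix}.\]
Up to sign, the entries of $A(u)$ are thus $P(x)$ and $P(x^-)$ with $x\in\{u,{}^-u\}$, and those of $A(v)$ are $P(y)$ and $P({}^-y)$ with $y\in\{v,v^-\}$. In all four cases $|P(xy)|\le N(uv)$.

Fix $x$ and $y$, and let $i=|x|$ and $j=i+1$. Excluding finitely many energies, put $G=(E-H_{xy})^{-1}$. Cramer's rule and expansion of the determinant give
\begin{align*}
P(x^-)P(y)&=P(xy)G(i,i),& P(x^-)P({}^-y)&=P(xy)G(i,j),\\
P(x)P({}^-y)&=P(xy)G(j,j),& P(x)P(y)&=P(xy)(1+G(i,j)).
\end{align*}
Let $\Gamma$ be the maximum of $|\langle\phi,G\phi\rangle|$ over the four choices of $(x,y)$ and the four unit vectors $\phi=e_i,\ e_j,\ (e_i\pm e_j)/\sqrt2$. By polarization, all the entries of $G$ displayed above have modulus at most $\Gamma$. Each of the $16$ products of an entry of $A(u)$ with an entry of $A(v)$ therefore has modulus at most $(1+\Gamma)N(uv)$, and so
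\[N(u)N(v)\le4(1+\Gamma)N(uv).\]
On $\cR(u,v,\delta)$ this forces $\Gamma>1/(8\delta)$. Sixteen applications of Lemma \ref{LEM.Boole} complete the proof.
\end{proof}

By contrast, at an energy in the spectrum some cancellation has to occur.

\begin{lemma}\label{LEM.Junction}
Let $X$ be minimal and let $E\in\Sigma$. There is a $V\in X$ such that, however $V$ is cut into nonempty finite words, some two consecutive words $u,v$ satisfy
\[N(uv)\le\frac{4N(u)N(v)}{\min\{N(u),N(v)\}}.\]
\end{lemma}

\begin{proof}
Take $V$ and $\psi$ from Theorem \ref{THM.Johnson}. To a cut between $n$ and $n+1$ attach the nonzero vector $(\psi(n+1),\psi(n))^T$. Choose a cut at which the length of this vector is at least half of its supremum over all cuts. Let $\Psi$ be the vector there, normalized to have length $1$, and let $u$ and $v$ be the words to the left and right. Then
\[\|A(v)\Psi\|_2\le2\qquad\text{and}\qquad\|A(u)^{-1}\Psi\|_2\le2.\]
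Let $\Phi$ be a unit vector orthogonal to $\Psi$. Since $\det A(u)=1$, we have $\|A(u)^T\Phi\|_2=\|A(u)^{-1}\Psi\|_2$. The identity
\[A(uv)=A(v)\Psi\,\Psi^TA(u)+A(v)\Phi\,\Phi^TA(u)\]
now gives $N(uv)\le2N(u)+2N(v)$, which implies the claim.
\end{proof}

We call an energy {\bf nonresonant} if there is a constant $K$ such that
\begin{equation}\label{EQN.Nonres}
N(uv)\ge(2+|uv|)^{-K}N(u)N(v)\qquad\text{whenever }uv\in\cL,
\end{equation}
and {\bf resonant} otherwise. Resonant energies play the role of Liouville numbers, and they are just as rare.

\begin{lemma}\label{LEM.Resonant}
If $p(n)=O(n^d)$, then the set of resonant energies has Hausdorff dimension zero.
\end{lemma}

\begin{proof}
For fixed $E$, the ratio $N(uv)/(N(u)N(v))$ is always positive. It is bounded away from $0$ on pairs with $|u|\le1$, because $N(v)\le N(u)N(uv)$, and similarly on pairs with $|v|\le1$. So for every $K\ge2$, a resonant energy belongs to infinitely many of the sets $\cR(u,v,|uv|^{-K})$ with $uv\in\cL$ and $|u|,|v|\ge2$. By Lemma \ref{LEM.Cancel}, the sets with $|uv|=n$ are covered by $O(n^{d+2})$ intervals of length at most $256n^{-K}$. Given $s>0$, choose $K$ with $Ks>d+3$. Then $\sum_nn^{d+2-Ks}$ converges, so the resonant energies have $s$ dimensional Hausdorff measure zero.
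\end{proof}

\section{Proof of Theorem \ref{THM.CutProj}}

The argument has three steps.
\begin{enumerate}
\item[(S1)] If $L(E)>0$, then some word with an exponentially large transfer matrix starts at every point of a ball of polynomial size.
\item[(S2)] Dirichlet's Theorem brings each point of a slightly smaller ball back to the original one. If $E$ is nonresonant, this nearly squares the size of the transfer matrix, at a small cost in length.
\item[(S3)] We can repeat (S2) indefinitely while keeping half of the radius. Every orbit visits the remaining ball with bounded gaps, and the size of these gaps is eventually irrelevant.
\end{enumerate}
The use of near multiplicativity of norms in an induction on scales goes back to the avalanche principle of Goldstein and Schlag \cite{GS}. Polynomial complexity is used to control sets of energies in \cite{ADZ}, together with a Diophantine hypothesis. Step (S2) is what removes that hypothesis here.

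\begin{lemma}\label{LEM.Main}
In the setting of Theorem \ref{THM.CutProj}, if $E$ is nonresonant and $L(E)>0$, then $E\notin\Sigma$.
\end{lemma}

\begin{proof}
Fix $K$ as in (\ref{EQN.Nonres}), and let $\ell$ be a large integer. For $j\ge0$ define
\[r_j=\frac{1+2^{-j}}{2\ell^2},\qquad Q_j=2^{j+2}\ell^2,\qquad\log\Lambda_j=\Big(\frac32\Big)^j\,\frac{L(E)\ell}{2},\]
so that $r_j=r_{j+1}+1/Q_j$. Starting from $n_0=\ell$, use Dirichlet's Theorem to choose $1\le q_j\le Q_j^d$ with $\|q_jn_j\alpha\|<1/Q_j$, and set $n_{j+1}=(q_j+1)n_j$. Then
\begin{equation}\label{EQN.Lengths}
\log(2+n_{j+1})\le C(j+1)^2\log\ell,
\end{equation}
with $C$ depending only on $d$. Since $(j+1)^2(2/3)^j$ is bounded, we may take $\ell$ so large that
\begin{equation}\label{EQN.Room}
(2+n_{j+1})^{2K}\le\Lambda_j^{1/2}\qquad\text{for all }j\ge0.
\end{equation}
By Kingman's Theorem we may also assume that $N(w(\omega,\ell))\ge\Lambda_0$ on a set of measure at least $1/2$. Choose $\omega_0$ in this set as in Lemma \ref{LEM.Regions}(ii). We claim that, for all $j\ge0$,
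\begin{equation}\label{EQN.Claim}
N(w(\omega,n_j))\ge\Lambda_j\qquad\text{for every regular }\omega\in B(\omega_0,r_j).
\end{equation}

For $j=0$ this follows from the choice of $\omega_0$. Suppose that it holds for $j$, and let $\omega\in B(\omega_0,r_{j+1})$ be regular. Both $\omega$ and $\omega+q_jn_j\alpha$ are regular points of $B(\omega_0,r_j)$. Hence $w(\omega,n_{j+1})=uzv$, where $z$ may be empty, $|u|=|v|=n_j$, and $N(u),N(v)\ge\Lambda_j$. Using (\ref{EQN.Nonres}) twice and then (\ref{EQN.Room}), we get
\[N(uzv)\ge(2+n_{j+1})^{-2K}N(u)N(z)N(v)\ge\Lambda_j^{3/2}=\Lambda_{j+1}.\]
This proves the claim.

All the balls in (\ref{EQN.Claim}) contain $B(\omega_0,\ell^{-2}/2)$. By minimality of the rotation, there is an $h$ such that any $h$ consecutive points of any orbit meet this ball. So every word $w\in\cL$ of length $n_j+h$ is obtained by adding $h$ letters to the ends of a word as in (\ref{EQN.Claim}). It follows that
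\[N(w)\ge c\Lambda_j,\]
with $c>0$ independent of $j$ and $w$.

Suppose now that $E\in\Sigma$. Apply Lemma \ref{LEM.Junction} with words of length $n_j+h$, and compare the result with (\ref{EQN.Nonres}). We find that
\[c\Lambda_j\le4(2+2n_j+2h)^K\qquad\text{for all }j.\]
The logarithm of the left side grows exponentially in $j$, while by (\ref{EQN.Lengths}) that of the right side is $O(j^2)$. This is a contradiction.
\end{proof}

Lemmas \ref{LEM.Regions}(i), \ref{LEM.Resonant} and \ref{LEM.Main} show that $\{E\in\Sigma:L(E)>0\}$ has Hausdorff dimension zero. If almost every $V_\omega$ had a period $q\ge1$, then $f$ would be invariant almost everywhere under the ergodic rotation by $q\alpha$, and so would be almost everywhere constant. Theorem \ref{THM.Kotani} therefore applies, and $\{E:L(E)=0\}$ has measure zero. Thus $|\Sigma|=0$, and the proof of Theorem \ref{THM.CutProj} is complete.

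\section{Proof of Theorem \ref{THM.Linear}}

A general subshift has no recurrence property like the one used in (S2). Instead we use the fact that, at suitable scales, its sequences are built from boundedly many pieces. The following lemma is proved in the appendix.

\begin{lemma}\label{LEM.Rank}
Under the hypotheses of Theorem \ref{THM.Linear} there is a constant $k$ with the following property. For every $M$ there is a set $\cW\subset\cL$ of at most $k$ words, each of length at least $M$, such that every $V\in X$ is a concatenation of words from $\cW$.
\end{lemma}

Choose an ergodic measure on $X$. It is not supported on a periodic orbit, since $X$ is minimal and infinite. By the theorems of Kotani, Kingman and Fubini, there is a $V\in X$ such that $N_E(V(1)\cdots V(n))\to\infty$ for almost every $E$. Let $\Lambda\ge40$. Since $\Sigma$ is bounded, we can choose $z\in\cL$ with $|z|\ge2$ such that
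\begin{equation}\label{EQN.Barrier}
N_E(z)\ge\Lambda^3
\end{equation}
for all $E\in\Sigma$ outside a set of measure $1/\Lambda$.

By minimality there is an $M$ such that every $w\in\cL$ of length at least $M$ can be written as $w=w_1zw_2$ with $|w_1|,|w_2|\ge2$. Take $\cW$ from Lemma \ref{LEM.Rank}, and fix such a factorization for each $w\in\cW$. Suppose that $E\in\Sigma$ satisfies (\ref{EQN.Barrier}) and lies in none of the at most $2k$ sets
\[\cR(w_1,z,1/\Lambda),\qquad\cR(w_1z,w_2,1/\Lambda).\]
Then $N_E(w)\ge\Lambda$ for all $w\in\cW$. By Lemma \ref{LEM.Junction}, $E$ lies in $\cR(u,v,5/\Lambda)$ for some $u,v\in\cW$. Lemma \ref{LEM.Cancel} now gives
\[|\Sigma|\le\frac{1+512k+1280k^2}{\Lambda}.\]
Letting $\Lambda\to\infty$ completes the proof. Note that the hypothesis on $p(n)$ was used only through Lemma \ref{LEM.Rank}.

\section{Proof of Theorem \ref{THM.Eigen}}

For an arc $J\subset\T$ write $V_J(n)=\lambda\chi_J(n\alpha)$ and $H_J=H_{V_J}$. All half-open arcs of a given length, of either kind, give elements of the same minimal subshift. Indeed, a finite piece of $V_J$ does not change when $J$ is moved slightly in the appropriate direction.

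The idea of the proof is as follows. If both endpoints of a closed arc lie on the orbit, then its potential differs from such an element at a single site. This defect can carry an isolated eigenvalue. Enlarging the arc creates infinitely many copies of the defect, which would normally resonate with the original. Their positions are the return times of the orbit to a short interval, as in Slater's gap problem \cite{Slater}. For a suitable enlargement all of the new copies come in pairs. The interaction within each pair moves its energy levels away, and the eigenvalue of the original defect survives.

An eigenvalue is called {\bf discrete} if it lies outside the essential spectrum. Eigenvectors are taken to be real and of norm $1$.

\begin{lemma}\label{LEM.Step}
Let $\alpha$ and $\lambda$ be as in Theorem \ref{THM.Eigen}. Let $J=[a,b]$ with $a,b\in\Z+\alpha\Z$ and $0\le b-a<1$, and suppose that $H_J$ has a discrete eigenvalue $E$ with eigenvector $\psi$. For every $\epsilon>0$ there is an $\eta\in(0,\epsilon)\cap(\Z+\alpha\Z)$ such that, for the open arc $J'=(a-\eta,b+\eta)$, the operator $H_{J'}$ has a discrete eigenvalue $E'$ and a corresponding eigenvector $\psi'$ with
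\[|E'-E|<\epsilon\qquad\text{and}\qquad\|\psi'-\psi\|_2<\epsilon.\]
\end{lemma}

\begin{proof}
Let $|q|<q'$ run through pairs of consecutive denominators of convergents to $\alpha$, with $q'/|q|\to\infty$. Choose the sign of $q$ so that $q\alpha\equiv\eta\pmod1$, where $\eta=\|q\alpha\|$. All estimates below are for pairs far enough along this sequence. The positive constants $C$ and $c$ may change from line to line, but they do not depend on the pair.

Let $n$ be the integer with $n\alpha\equiv b$, and put $W_0=V_{[a,b)}$. Then $V_J=W_0+\lambda\chi_{\{n\}}$. The spectrum of $H_{W_0}$ has no isolated points, so it equals the essential spectrum of $H_J$. Hence $G_0=(H_{W_0}-E)^{-1}$ exists, and $\psi=-\lambda\psi(n)G_0e_n$. It follows that $\psi$ decays exponentially, that $\psi(n)\ne0$, and that
\begin{equation}\label{EQN.Diag}
G_0(n,n)=-1/\lambda.
\end{equation}

We first show that the number $t=G_0(n,n+q)$ satisfies
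\begin{equation}\label{EQN.Hop}
|t|\ge e^{-C|q|}.
\end{equation}
The function $\chi_{[a,b)}$ is continuous from the right, so $W_0(\cdot+q)\to W_0$ pointwise. The resolvent identity and Lemma \ref{LEM.CT} then give $G_0(n+q,n+q)\to-1/\lambda$. If $i<j$ are the sites $n$ and $n+q$ in increasing order, then (\ref{EQN.Weyl}) shows that
\[G_0(i,i)G_0(j,j)=t\,\phi_+(i)\phi_-(j).\]
The left side tends to $\lambda^{-2}$, and the fixed solutions $\phi_\pm$ grow at most exponentially. This proves (\ref{EQN.Hop}).

Next, split $J'$ into $(a-\eta,b-\eta]$ and $(b-\eta,b+\eta)$. This gives
\[V_{J'}=W+\lambda\chi_D+\lambda\chi_{\{n\}},\]
where $W=V_{(a-\eta,b-\eta]}$ and $D=\{n+j:0<\|j\alpha\|<\eta\}$. The set $D$ is the disjoint union of the pairs
\[\{n+j,\ n+j+q\},\qquad j\alpha\in(-\eta,0)\bmod1.\]
By (\ref{EQN.Best}), distinct values of $j$ here differ by at least $q'$. So points in different pairs are at least $q'-|q|$ apart.

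For such a $j$, the translate $W(\cdot+j)$ is the potential of the arc $(a-s,b-s]$, for some $0<s<\eta$. This arc differs from $[a,b)$ only within $(a-s,a)\cup(b-s,b)$. Since $a$ and $b$ are fixed points of the set $\Z+\alpha\Z$, it follows from (\ref{EQN.Best}) that
\begin{equation}\label{EQN.Agree}
W(\cdot+j)=W_0\quad\text{on }[-q'/2,q'/2].
\end{equation}
For the same reason, $V_{J'}=V_J$ on this interval.

The operators $H_W$ and $H_{W_0}$ have the same spectrum, so $G=(H_W-E)^{-1}$ exists and satisfies the same exponential bound as $G_0$. Let $\Pi:\ell^2(\Z)\to\ell^2(D)$ be the restriction map, and consider
\[M=\lambda^{-1}I+\Pi G\Pi^*.\]
By (\ref{EQN.Diag}), (\ref{EQN.Agree}) and the resolvent identity, the block of $M$ on each pair is within $Ce^{-cq'}$ of the matrix
\[\begin{pmatrix}0&t\\t&\lambda^{-1}+G_0(n+q,n+q)\end{pmatrix}.\]
This matrix has bounded entries and determinant $-t^2$, so by (\ref{EQN.Hop}) its inverse has norm at most $e^{C|q|}$. The entries of $M$ joining different pairs form an operator of norm at most $Ce^{-cq'}$, as we see by summing the bound of Lemma \ref{LEM.CT} along rows and columns. Since $q'/|q|\to\infty$, we conclude that $M$ is invertible, with $\|M^{-1}\|_2\le e^{C|q|}$.

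Let $\widetilde H$ be the operator with potential $W+\lambda\chi_D$. Direct multiplication shows that
\[(\widetilde H-E)^{-1}=G-G\Pi^*M^{-1}\Pi G.\]
Thus $\widetilde H$ has no spectrum in $(E-g,E+g)$, where $g=e^{-C|q|}$. The operator $H_{J'}$ is a rank one perturbation of $\widetilde H$, so its spectral projection $P$ for this interval has rank at most one. On the other hand, $V_{J'}=V_J$ on $[-q'/2,q'/2]$ and $\psi$ decays exponentially. Therefore
\[\|\psi-P\psi\|_2\le g^{-1}\|(H_{J'}-E)\psi\|_2\le Ce^{C|q|-cq'}\longrightarrow0.\]
Hence $P$ has rank one, and $\psi'=P\psi/\|P\psi\|_2$ is an eigenvector for a discrete eigenvalue $E'$ with $|E'-E|<g$. Since $\eta\to0$, $g\to0$ and $\psi'\to\psi$, the lemma follows.
\end{proof}

Replacing an arc by its complement and $\lambda$ by $-\lambda$ changes the operator only by an additive constant. So Lemma \ref{LEM.Step} also allows us to pass from a nonempty open arc $(a,b)$ to a closed arc $[a+\eta,b-\eta]$, with the same conclusions.

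We start with $J_0=\{0\}$. The potential is then supported at a single site, and $H_{J_0}$ has the discrete eigenvalue $E_0=\operatorname{sgn}(\lambda)\sqrt{4+\lambda^2}$. Applying the two forms of the lemma in turn, we obtain arcs $J_k$ with endpoints $\pm b_k$, where
\[b_k=\eta_1-\eta_2+\cdots+(-1)^{k+1}\eta_k.\]
These arcs are open for odd $k$ and closed for even $k$. We also obtain eigenvalues $E_k$ and eigenvectors $\psi_k$ of $H_{J_k}$. By choosing $\epsilon$ small at each step we can arrange that
\begin{enumerate}
\item[(i)] $|E_{k+1}-E_k|<2^{-k}$ and $\|\psi_{k+1}-\psi_k\|_2<2^{-k}$,
\item[(ii)] $\eta_1<1/4$ and $\eta_{k+1}<\eta_k/2$, and
\item[(iii)] $\eta_{k+1}<\|b_k-i\alpha\|$ whenever $|i|\le k$ and $i\alpha\not\equiv b_k\pmod1$.
\end{enumerate}
By (ii), $b_k$ converges to some $b\in(0,1/4)$, and $0<|b-b_k|<\eta_{k+1}$. Together with (iii), this shows that $b\notin\Z+\alpha\Z$. The orbit therefore avoids $\pm b$, so $V_{J_k}\to V_{[-b,b]}$ pointwise. By (i), $E_k$ converges to some $E$, and $\psi_k$ converges in $\ell^2(\Z)$ to a unit vector $\psi$. Passing to the limit at each site gives $H_{[-b,b]}\psi=E\psi$. This proves Theorem \ref{THM.Eigen}.

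\appendix
\section{Graph theoretic proof of Lemma \ref{LEM.Rank}}

Decompositions of this kind are well known, and go back to Boshernitzan \cite{Bosh}; see \cite{DDMP} for a stronger statement. We give a short proof using the Rauzy graph, which is the type of graph used to prove the Steinhaus Theorem in the appendix of \cite{HKSW}.

Since $\liminf p(n)/n<\infty$, there is an integer $s\ge1$ such that $p(n+1)-p(n)\le s$ for infinitely many $n$. For such an $n$, consider the directed graph whose vertices are the words of length $n$ in $\cL$. Each word $w\in\cL$ of length $n+1$ gives an edge from $w^-$ to ${}^-w$, labelled by the first letter of $w$. Every $V\in X$ is the sequence of labels along a bi-infinite path.

Call a vertex a branch vertex if at least two edges leave it. There are at most $s$ branch vertices, and at most $2s$ edges leave them. There is at least one branch vertex because $X$ is infinite, and by minimality the path of $V$ visits it with bounded gaps. Cut the path at all of its visits to branch vertices. Each resulting segment is determined by its first edge, so at most $2s$ different segments occur.

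Now collect consecutive segments in groups of $s$, and let $\cW$ be the set of words labelling the groups, as $V$ ranges over $X$. Then $\cW$ has at most $k=(2s)^s$ elements. Each group visits some branch vertex twice. If the two visits are $m$ steps apart, then $\cL$ contains a word of length $n+m$ with period $m$. If this happened with $m<M$ for arbitrarily large $n$, then $X$ would contain a periodic sequence, which is impossible. So for large $n$ every word in $\cW$ has length at least $M$.

\end{document}
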